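\documentclass[11pt,letterpaper]{article}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm,mathtools}
\usepackage[T1]{fontenc}
\usepackage{lmodern}
\usepackage{enumitem}
\usepackage[colorlinks=true,linkcolor=blue,citecolor=blue,urlcolor=blue]{hyperref}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{fact}[theorem]{Fact}
\newcommand{\F}{\mathbb F}
\newcommand{\K}{\mathbb K}
\newcommand{\Q}{\mathbb Q}
\newcommand{\cR}{\mathcal R}
\newcommand{\cU}{\mathcal U}
\newcommand{\cW}{\mathcal W}
\newcommand{\cT}{\mathcal T}
\newcommand{\cB}{\mathcal B}
\newcommand{\cH}{\mathcal H}
\newcommand{\fm}{\mathfrak m}
\newcommand{\eps}{\varepsilon}
\newcommand{\T}{^{\mathsf T}}
\newcommand{\tp}{^{\mathrm{top}}}
\newcommand{\poly}{\operatorname{poly}}
\newcommand{\res}{\operatorname{res}}

\title{Factoring Noncommutative Circuits in Polynomial Time}
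\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We give a randomized polynomial-time algorithm that factors a noncommutative circuit of polynomial degree into irreducibles, over finite fields and over $\Q$. If the input has size $s$ and degree at most $D$, each factor is returned as a circuit of size $O(sD^2)$. Arvind and Joglekar recently proved the size bound $O(sD^6)$, with a construction that must be given data about the cofactors. Their factorization algorithms for circuits need an NP oracle or a stronger one.

The proof identifies the right factors of a polynomial with the common invariant subspaces of a family of matrices of dimension $O(D^2\log(D+1))$. This dimension does not depend on the branching-program size of the polynomial, which can be exponential. The span of the family is computed by identity testing.

It follows that circuit factorization is deterministically equivalent to identity testing together with univariate factorization. Formulas and algebraic branching programs over $\Q$ can be factored in deterministic polynomial time. The algorithm also works with black-box access, and it can list all factorizations with polynomial delay. Over every field, we show that each factor of a size-$s$ formula has a formula of size $s^{1+o(1)}$, improving $O(s^4)$.
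\end{abstract}

\section{Introduction}

Let $f$ be a nonzero element of the free algebra $\F\langle X\rangle$, given by a circuit of size $s$ and a degree bound $D$. There are two basic questions about an identity $f=agb$. How large a circuit does $g$ need? Can such a circuit be found from the circuit for $f$ alone? For commutative polynomials, Kaltofen~\cite{Kal89} treated both questions together.

Arvind and Joglekar~\cite{AJ26} recently gave a polynomial bound for the first question. Their main theorem provides circuits of size $O(sD^3)$ for left and right factors, and of size $O(sD^6)$ for arbitrary factors. The construction is efficient once a longest word of each cofactor and certain coefficients of that cofactor are supplied. Without these data, their algorithms over finite fields run in $\mathsf{FP}^{\Sigma_2^{\mathsf P}}$, or in expected polynomial time with an NP oracle. They leave open whether the data can be found in polynomial time, whether the dependence on $D$ can be lowered, and whether bit lengths can be controlled over $\Q$.

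We improve both parts of their theorem. The size bound becomes $O(sD^2)$ for every factor, and the cofactor data are computed in randomized polynomial time.

\subsection{Main results}

In the first theorem the field is arbitrary, and a field constant costs one gate.

\begin{theorem}[Circuits and formulas for factors]\label{thm:size}
Let $f=agb\ne0$, and put $\ell=1+\deg a+\deg b$.
\begin{enumerate}[label=(\roman*),leftmargin=*]
\item If $f$ has a circuit of size $s$, then $g$ has a circuit of size $O(s\ell^2)$. This is $O(sD^2)$ when $D\ge\max(1,\deg f)$.
\item If $f$ has a formula of size $s$, then $g$ has a formula of size $s\cdot2^{O(\sqrt{\log s})}$.
\end{enumerate}
\end{theorem}

The formula bounds in~\cite{AJ26} are $O(s^2)$ for left and right factors and $O(s^4)$ in general.

A \emph{complete factorization} writes $f$ as a nonzero scalar times an ordered product of nonconstant irreducible polynomials. Running times below count bit operations, and $D\ge1$ is given in unary. Over $\Q$ we also charge for the formal degree of an input circuit, so that repeated squaring cannot create numbers of exponential length. Section~\ref{sec:bits} states the conventions.

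\begin{theorem}[Finding the factors]\label{thm:main}
Let $\F$ be $\Q$ or an explicitly represented finite field, and let $f\in\F\langle X\rangle$ be nonzero of degree at most $D$.
\begin{enumerate}[label=(\roman*),leftmargin=*]
\item Given a circuit of size $s$ for $f$, a complete factorization can be computed in randomized polynomial time with bounded error. Each factor is output as a circuit of size $O(sD^2)$.
\item The algorithm is deterministic if it has oracles for identity testing of noncommutative circuits of polynomial degree and for univariate factorization over $\F$. Conversely, both oracle problems reduce to factorization.
\item If $f$ is given by a formula or an algebraic branching program (ABP), no identity-testing oracle is needed, and the factors are output in the same model. The algorithm is then deterministic. Its running time is polynomial over $\Q$, and polynomial in the input length and $p$ over a finite field of characteristic $p$.
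\item Given a black box that evaluates $f$ on matrices, black boxes for the factors in a complete factorization can be constructed in randomized polynomial time.
\end{enumerate}
In each setting, all complete factorizations of $f$, up to rescaling of the factors, can be listed with polynomial delay.
\end{theorem}

To our knowledge, polynomial-time factorization of general inputs over $\Q$ was not previously known even for formulas, with or without randomness.

\subsection{The idea of the proof}

Put $n=\deg f$. Choose a tuple $A$ of $k\times k$ matrices, with $k$ about $n$, at which both $f$ and its top homogeneous component are invertible. Then $f(tA)$ is a matrix polynomial in one commuting variable $t$. Remainders modulo $f(tA)$ form a space $\cU$ of dimension $nk$. A right factor $h$ of $f$ determines the subspace of remainders that are left multiples of $h(tA)$. This subspace is invariant under multiplication by $t$. Other subspaces may be invariant too, because $f(tA)$ may have factors that do not come from $f$.

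We exclude these by adding more operators. A residue formula sends a vector of $\cU$ to a polynomial in $X$. We apply at most $n$ difference operators to this polynomial and evaluate the result at $tA$ to return to $\cU$. Each step preserves right divisibility by any right factor of $f$. The converse is the main point: a subspace invariant under all these operators comes from a right factor. The proof starts with a vector of least degree in the subspace and runs a Euclidean descent.

There are exponentially many operators, but they are the coefficients of a matrix of polynomials with small circuits. Identity testing therefore finds their span. It remains to compute a maximal chain of invariant subspaces. Over $\Q$ this is difficult for general matrices. Here it is easy, because no subquotient is a direct sum of two isomorphic nonzero modules.

For the size bounds, we remove both cofactors with a single automaton. Only one row and one column of the resulting matrices need to be computed at each gate. The remaining nonscalar block enters the output linearly and can be eliminated.

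\subsection{Relation to earlier work}

The closest work is~\cite{AJ26}. Lemma~\ref{lem:extract} is its extraction identity, for which we include a short proof. That paper also exploits the scalar blocks of its automaton in the formula case. Matrix substitution by automata goes back to~\cite{AMS10}. Our elimination of the last block is a reverse pass in the style of~\cite{BS83}. The formula bound uses the size--depth tradeoff of~\cite{BCE95,BB94}, whose noncommutative form is recorded in~\cite{FLMST23}.

Homogeneous and multilinear circuits were factored in~\cite{AJR18}. Formulas and ABPs over finite fields were factored in randomized polynomial time in~\cite{AJ22,AJ25}, by linearizing the input and finding invariant subspaces. Over $\Q$, factoring general $4\times4$ linear matrices is as hard as factoring square-free integers~\cite{AJ23}, which was an obstacle to extending that method. Parts (ii) and (iv) of Theorem~\ref{thm:main} are counterparts of the commutative results of~\cite{KSS15} and~\cite{KT90}. A recent preprint~\cite{OAI26} announces deterministic polynomial-time univariate factorization over prime fields. That result would remove the dependence on $p$ in part (iii), but we do not use it.

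Factors are also related to invariant subspaces in~\cite{HKV18,HKV22,Sch19,AM24}. In particular, \'Anh and Mantese~\cite{AM24} associate a finite-dimensional module to a polynomial with nonzero constant term, and they use a Euclidean algorithm in it. For $k=1$ and $A=0$, our difference operators are their module action. The spaces in these works have dimension comparable to the ABP size of $f$, which can be exponential in its circuit size~\cite{Nis91}. What is new here is a space whose dimension is polynomial in the degree alone, together with the proof that words of length $n$ in the operators suffice.

The space $\cU$ is the usual companion space of a matrix polynomial~\cite{GLR82}. Passing to it is similar in spirit to condensation in computational representation theory. Lemma~\ref{lem:free} is a form of the classical distributivity of factor lattices in free algebras~\cite[Chapter~4]{Cohn06}. We prove the form that we need.

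\section{Polynomials, circuits, and fields}\label{sec:prelim}

Write $\cR=\F\langle X\rangle$, and let $\cR_{<n}$ be the space of polynomials of degree less than $n$. The coefficient of a word $w$ in $p$ is $[w]p$, and $\eps$ is the empty word. For a tuple $A=(A_x)_{x\in X}$ of square matrices, $A_w$ is the ordered product along $w$. Coordinate column vectors are written $e_i$. Circuits have binary gates and no divisions, and ABP edges carry affine linear labels.

The top homogeneous component of $p\ne0$ is $p\tp$. We have $(pq)\tp=p\tp q\tp\ne0$, so degrees add. If $f=agb$ and $w$ is a longest word of $f$, cut $w$ into pieces of lengths $\deg a,\deg g,\deg b$. Then $[w]f$ is the product of the coefficients of these pieces in $a,g,b$. Hence each piece is a longest word of its polynomial. We call $h$ a \emph{right factor} of $f$ if $f\in\cR h$.

\subsection{Inputs and binary length}\label{sec:bits}

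In the algorithms, $\F$ is $\Q$ or a finite field presented by an irreducible polynomial over its prime field. The \emph{formal degree} of a circuit is $1$ at every input gate, constants included. It is the maximum of the two incoming values at a sum, and their sum at a product. Over $\Q$, the formal degree is counted in unary as part of the input length. For a formula it is at most the size. Some restriction is necessary, since $x^2-2^{2^s}$ has a circuit of size $O(s)$, while its factors have coefficients of exponential length.

A black box returns $f(A)$ for any tuple $A$ of square matrices over $\F$. It comes with $|X|$ and $D$ in unary. Over $\Q$ we assume that $f$ then has integer coefficients, and that a bound on their length is given in unary.

In all these models, $f(A)$ is obtained in time polynomial in the input length and the length of $A$. For a rational circuit, let $N$ be a common denominator of its constants and let $H\ge1$ bound their absolute values. By induction, a gate of depth $r$ and formal degree $\delta$ computes $N^{-\delta}$ times an integer polynomial whose coefficients have absolute sum at most $(2^rNH)^\delta$. This bounds all intermediate values.

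\subsection{Algorithms that we use}

\begin{fact}[Identity testing]\label{fact:pit}
A nonzero polynomial of degree at most $L$, where $L\ge1$, is nonzero with probability at least $1/2$ on random $(L+1)\times(L+1)$ matrices with entries from a set of $2L$ field elements~\cite{BW05}. Identity testing for ABPs is in deterministic polynomial time~\cite{RS05}.
\end{fact}

When $\F$ is too small, we use an extension field and write its elements as matrices over $\F$.

\begin{fact}[Univariate factorization]\label{fact:uni}
Univariate polynomials over $\Q$ can be factored in deterministic polynomial time~\cite{LLL82}. Over a finite field of characteristic $p$, they can be factored in randomized polynomial time, and in deterministic time polynomial in the input length and $p$~\cite{Ber70}.
\end{fact}

\begin{fact}[Structure of algebras~\cite{FR85,Ron90}]\label{fact:alg}
Let $\cB$ be an algebra over $\Q$ or a finite field, given by a basis of matrices. Its radical, and the simple components of its quotient by the radical, can be computed in deterministic polynomial time with an oracle for univariate factorization. In particular, bases of all maximal two-sided ideals of $\cB$ can be computed in this way.
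\end{fact}

\section{Removing both cofactors in one pass}\label{sec:size}

The \emph{cofactor data} of a right cofactor consist of one of its longest words and the coefficients of all suffixes of that word. For a left cofactor, use prefixes instead.

\begin{lemma}[Extraction~\cite{AJ26}]\label{lem:extract}
Let $b\ne0$ have degree $d$. From its cofactor data one can write down $(d+1)\times(d+1)$ scalar matrices $C_x$, a row $\gamma$, and a column $\gamma'$ such that
\[
 \sum_{u,v}[uv](qb)\,(\gamma C_v\gamma')\,u=q\qquad\text{for every }q\in\cR.
\]
\end{lemma}
\begin{proof}
Let $w_1\cdots w_d$ be the chosen word and $c$ its coefficient. Put $\alpha_i=c^{-1}[w_{i+1}\cdots w_d]b$ for $0\le i\le d$, so $\alpha_0=1$. For $1\le i\le d$, let $C_xe_i=e_{i-1}$ if $x=w_i$, and $C_xe_i=0$ otherwise. Define $C_xe_0$ so that $C_x$ annihilates $z=\sum_i\alpha_ie_i$. Take $\gamma=c^{-1}e_0\T$ and $\gamma'=e_d$.

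If $|v|\le d$, then $C_ve_d=e_{d-|v|}$ when $v$ is a suffix of the chosen word, and $C_ve_d=0$ otherwise. Thus $\gamma C_v\gamma'=0$ for $|v|<d$, and $b(C)\gamma'=cz$.

By linearity, assume that $q$ is a word. A cut made after at least one letter of a word of $b$ has $|v|<d$ and contributes zero. The other cuts contribute $\sum_{q=ur}(\gamma C_rb(C)\gamma')u=\sum_{q=ur}(e_0\T C_rz)u$. Only $r=\eps$ survives, and it gives $q$.
\end{proof}

Now let $f=agb$. Reversing words and transposing matrices gives corresponding matrices $B_x$, a row $\beta$, and a column $\beta'$ for the left cofactor $a$. The two identities together give
\begin{equation}\label{eq:two-sided}
 g=\sum_{u,y,v}[uyv]f\,(\beta B_u\beta')(\gamma C_v\gamma')\,y,
\end{equation}
where $u,y,v$ range over words. Define
\[
 M_x=\begin{pmatrix}B_x&\beta'x&\beta'\gamma\,x\\0&x&\gamma x\\0&0&C_x\end{pmatrix},
 \qquad\text{so that}\qquad
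 p(M)=\begin{pmatrix}p(B)&L_p&Z_p\\0&p&R_p\\0&0&p(C)\end{pmatrix}.
\]
Here $L_p$ is a column and $R_p$ is a row. A path from the first block to the third reads a word $u$, copies a nonempty word $y$, and reads a word $v$. Therefore $Z_p=\sum_{y\ne\eps}[uyv]p\,B_u\beta'\gamma C_v\,y$, and
\begin{equation}\label{eq:g}
 g=g(0)+\beta Z_f\gamma'.
\end{equation}
The constant is also easy to compute. By~\eqref{eq:two-sided}, $g(0)=\beta(f(B)\beta'\gamma+E)\gamma'$, where $E$ is the upper-right block of $f$ evaluated at the scalar matrices $\left(\begin{smallmatrix}B_x&\beta'\gamma C_x\\0&C_x\end{smallmatrix}\right)$.

The blocks are linear in $p$ and vanish at constants. Block multiplication gives
\begin{align}
 L_{pq}&=p(B)L_q+L_p\,q,\qquad R_{pq}=p\,R_q+R_p\,q(C),\label{eq:LR}\\
 Z_{pq}&=p(B)Z_q+Z_p\,q(C)+L_pR_q.\label{eq:Z}
\end{align}
The matrices $p(B)$ and $q(C)$ are scalar and have dimension at most $\ell$.

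\subsection{Circuits}

\begin{proof}[Proof of Theorem~\ref{thm:size}(i)]
Keep the original circuit. For each gate polynomial $p$, precompute $p(B)$ and $p(C)$, and use their entries as constants. By~\eqref{eq:LR}, all the vectors $L_p$ and $R_p$ can be computed with $O(\ell^2)$ new gates per original gate.

We do not compute the blocks $Z_p$. Instead, attach to each gate a linear functional $\varphi$ on matrices, with scalar coefficients. Initially the output gate has $\varphi(Z)=\beta Z\gamma'$, and all other gates have zero. Process the gates in reverse topological order, as follows.
\begin{itemize}[leftmargin=*]
\item At a sum, add $\varphi$ to the functional of each input.
\item At a product $pq$, add $Z\mapsto\varphi(Zq(C))$ to the functional of the left input and $Z\mapsto\varphi(p(B)Z)$ to that of the right input. Record the polynomial $\varphi(L_pR_q)$.
\item At a variable $x$, record $\varphi(\beta'\gamma)x$. At a constant, do nothing.
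\end{itemize}
By~\eqref{eq:Z}, the following invariant holds: $\beta Z_f\gamma'$ is the sum of the recorded polynomials and of the values $\varphi(Z_p)$ at the unprocessed gates. At the end only the recorded polynomials remain. Each product gate records a polynomial $\sum_{i,j}c_{ij}(L_p)_i(R_q)_j$ with scalar $c_{ij}$, which costs $O(\ell^2)$ gates. Equation~\eqref{eq:g} completes the circuit.
\end{proof}

For left and right factors, the bound can be made to depend only on the smaller of the two degrees, provided that $f$ is invertible at a small matrix point.

\begin{corollary}[Inputs of large degree]\label{cor:large}
Let $f=gh$ have a circuit of size $s$ and arbitrary degree. Suppose that $f(A)$ is invertible for a tuple $A$ of $k\times k$ matrices over $\F$. Then $g$ and $h$ have circuits of size $\poly(s,k,d)$, where $d=\min(\deg g,\deg h)$.
\end{corollary}
\begin{proof}
By reversal, assume $d=\deg g$. Theorem~\ref{thm:size}(i) gives a circuit of size $O(s(d+1)^2)$ for $h$. Let $Y_x$ be matrices of new noncommuting variables. Since $h(A)$ is invertible, $g(A+Y)=f(A+Y)h(A+Y)^{-1}$ as matrices of power series. The left side has degree at most $d$. Expand the inverse as a geometric series through order $d$, and retain the homogeneous components of the product through degree $d$. This costs $\poly(s,k,d)$ gates. Substituting $Y_x=xI-A_x$ gives $gI$.
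\end{proof}

\subsection{Formulas}

We recall the proof of the tradeoff from~\cite{BCE95,BB94,FLMST23}, since we use it with a growing parameter.

\begin{lemma}[Balancing]\label{lem:balance}
Let $K\ge2$ and $\delta=1/\log_2K$. A formula with $N$ leaves has an equivalent formula with at most $N^{1+\delta}$ leaves and depth $O(K\log N)$.
\end{lemma}
\begin{proof}
For $N\ge2$, take a deepest node with more than $(1-1/K)N$ leaves below it. It is an internal node, computing $p\circ q$ with $\circ\in\{+,\times\}$. Let $r<N/K$ be the number of other leaves. The whole formula equals $p'(p\circ q)p''+p'''$, with trivial terms omitted. Here $p'$ and $p''$ are the products of the left and right siblings at product gates above the node, and they have at most $r$ leaves together. The formula $p'''$ results from setting the node to zero and simplifying, and it has at most $r$ leaves.

Each of the five pieces has at most $(1-1/K)N$ leaves. Balance them recursively. Each level of the recursion adds at most four to the depth. The number of leaves is at most $(N-r)N^\delta+2r(N/K)^\delta=N^{1+\delta}$.
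\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:size}(ii)]
Consider a formula for $f$ with $N$ leaves and depth $\Delta$. For a node computing $p$, a scalar row $\xi$, and a scalar column $\eta$, we construct formulas for $\xi L_p$, $R_p\eta$, and $\xi Z_p\eta$. At a leaf each is a scalar multiple of a variable or zero. At a sum we recurse on both children. At a product we use
\begin{align*}
 \xi L_{pq}&=(\xi p(B))L_q+(\xi L_p)\,q,\qquad
 R_{pq}\eta=p\,(R_q\eta)+R_p(q(C)\eta),\\
 \xi Z_{pq}\eta&=(\xi p(B))Z_q\eta+\xi Z_p(q(C)\eta)+(\xi L_p)(R_q\eta).
\end{align*}
The vectors $\xi p(B)$ and $q(C)\eta$ are precomputed.

Each rule for $L$ or $R$ makes one recursive call per child and copies one original subtree. Subtrees at a fixed depth are disjoint. Hence these formulas have size $O(N'(\Delta+1))$ at a node with $N'$ leaves. The rule for $Z$ makes one recursive call per child and uses one $L$-formula and one $R$-formula. The same count gives size $O(N(\Delta+1)^2)$ for $\beta Z_f\gamma'$.

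Apply this construction after Lemma~\ref{lem:balance} with $K=2^{\sqrt{\log_2s}}$, assuming $s\ge2$. Then $N\le sK$ and $\Delta=O(K\log s)$, which proves the bound.
\end{proof}

Both constructions take polynomial time when the cofactor data are known. Over $\Q$, the matrices $p(B)$ and $p(C)$ have polynomial length by Section~\ref{sec:bits}. Each functional $\varphi$ is a sum over at most $2^s$ paths from the output. Along one path, the formal degrees of the siblings at product gates sum to at most the formal degree of the circuit. So the coefficients of $\varphi$ also have polynomial length.

\section{Right factors as invariant subspaces}\label{sec:structure}

In this section $\F$ is any field and $f$ has degree $n\ge1$. A \emph{regular point} is a tuple $A$ of $k\times k$ matrices over $\F$ such that $f(A)$ and $f\tp(A)$ are invertible. Fix such a point. Lemma~\ref{lem:point} will construct one.

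Let $t$ be a commuting variable and write $\bar p=p(tA)$. If $f=gh$, then $g(A)$, $h(A)$, $g\tp(A)$, and $h\tp(A)$ are invertible. In particular, $\bar h$ has degree $\deg h$ and an invertible leading coefficient.

Let $\cU_{<d}$ be the space of rows in $\F[t]^k$ of degree less than $d$, and put $\cU=\cU_{<n}$. For a right factor $h$ of degree $d$, define
\[
 \cU_h=\cU\cap\F[t]^k\,\bar h=\{Q\bar h:Q\in\cU_{<n-d}\}.
\]
Division with remainder gives
\begin{equation}\label{eq:complement}
 \cU=\cU_h\oplus\cU_{<d},\qquad\dim\cU_h=k(n-d).
\end{equation}
Note that $\cU_1=\cU$ and $\cU_f=0$.

\subsection{The operators}

For $x\in X$, define the matrix-valued derivatives
\[
 \partial^t_xp=\sum_{u,v}[uxv]p\;t^{|u|}A_u\,v,\qquad
 \partial_xp=\sum_{u,v}[uxv]p\;A_u\,v.
\]
The entries of $\partial_xp$ lie in $\cR$ and have degree less than $\deg p$. Two identities follow by checking them on words:
\begin{align}
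 \partial^t_x(pq)&=(\partial^t_xp)\,q+\bar p\,\partial^t_xq,\label{eq:leibniz}\\
 pI-p(A)&=\sum_{x\in X}\bigl(x\,\partial_xp-(\partial_xp)A_x\bigr).\label{eq:taylor}
\end{align}
For a word $p$, the right side of~\eqref{eq:taylor} telescopes. Put
\[
 \Theta_xp=\partial_xp-p(A)f(A)^{-1}\partial_xf.
\]
For $1\le i,j\le k$ and $x\in X$, we use four kinds of linear maps:
\begin{center}
\renewcommand{\arraystretch}{1.35}
\begin{tabular}{l|l}
Map & Definition\\\hline
$\tau:\cU\to\cU$ & $\tau P$ is the remainder of $tP$ modulo $\F[t]^k\bar f$\\
$\sigma_{x,j}:\cU\to\cR_{<n}$ & $\sigma_{x,j}P=\res\bigl(P\bar f^{-1}(\partial^t_xf)e_j\bigr)$\\
$\theta_{x,i,j}:\cR_{<n}\to\cR_{<n}$ & $\theta_{x,i,j}\,p=(\Theta_xp)_{ij}$\\
$\rho_i:\cR_{<n}\to\cU$ & $\rho_ip=e_i\T\bar p$
\end{tabular}
\end{center}
Here $\bar f^{-1}$ is expanded in powers of $t^{-1}$, and $\res$ takes the coefficient of $t^{-1}$. Explicitly, if the row $c_l$ is the coefficient of $t^{-l-1}$ in $P\bar f^{-1}$, then
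\begin{equation}\label{eq:sigma}
 \sigma_{x,j}P=\sum_{u,v}[uxv]f\,(c_{|u|}A_ue_j)\,v.
\end{equation}
For a sequence $\omega=\omega_1\cdots\omega_r$ of triples $(x,i,j)$, write $\theta_\omega=\theta_{\omega_r}\cdots\theta_{\omega_1}$. The empty sequence gives the identity. Our family of operators on $\cU$ is
\[
 \cT=\{\tau\}\cup\{\rho_i\theta_\omega\sigma_{x,j}:\ |\omega|\le n,\ x\in X,\ 1\le i,j\le k\}.
\]

\begin{lemma}[Divisibility is preserved]\label{lem:preserve}
Let $h$ be a right factor of $f$. Then $\tau\cU_h\subseteq\cU_h$ and $\sigma_{x,j}\cU_h\subseteq\cR h$. If $p\in\cR_{<n}\cap\cR h$, then $\theta_{x,i,j}\,p\in\cR h$ and $\rho_ip\in\cU_h$.
\end{lemma}
\begin{proof}
Write $f=gh$. The claims for $\tau$ and $\rho_i$ hold because $p\mapsto\bar p$ is multiplicative. If $P=Q\bar h$, then~\eqref{eq:leibniz} gives
\[
 P\bar f^{-1}\partial^t_xf=Q\bar g^{-1}(\partial^t_xg)\,h+Q\,\partial^t_xh.
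\]
The last term is a polynomial in $t$ and has no residue. So $\sigma_{x,j}P\in\cR h$. If $p=qh$, use~\eqref{eq:leibniz} at $t=1$ for both $p$ and $f$. The two terms containing $\partial_xh$ cancel, leaving
\[
 \Theta_xp=\bigl(\partial_xq-q(A)g(A)^{-1}\partial_xg\bigr)h.\qedhere
\]
\end{proof}

\begin{lemma}[Degrees are preserved]\label{lem:degree}
If $P\in\cU$ is nonzero of degree $d$, then every $\sigma_{x,j}P$ has degree at most $d$, and at least one has degree exactly $d$.
\end{lemma}
\begin{proof}
Let $c\ne0$ be the leading coefficient of $P$. The leading term of $P\bar f^{-1}$ is $cf\tp(A)^{-1}t^{d-n}$. Thus $c_l=0$ for $l<n-d-1$, and $c_{n-d-1}=cf\tp(A)^{-1}$. A nonzero term of~\eqref{eq:sigma} therefore has $|u|\ge n-d-1$, and hence $|v|\le d$.

Suppose that all the degree-$d$ components vanish. Then, for each $x$ and each word $v$ of length $d$,
\[
 \sum_{|u|=n-d-1}[uxv]f\;c_{n-d-1}A_u=0.
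\]
Multiply on the right by $A_{xv}$ and sum over $x$ and $v$. The result is $c_{n-d-1}f\tp(A)=0$, which says that $c=0$. This is a contradiction.
\end{proof}

\subsection{The lifting theorem}

\begin{theorem}[Invariant subspaces come from factors]\label{thm:lift}
The $\cT$-invariant subspaces of $\cU$ are exactly the spaces $\cU_h$, where $h$ is a right factor of $f$. Moreover:
\begin{enumerate}[label=(\roman*),leftmargin=*]
\item If $P$ is a nonzero vector of least degree in $\cU_h$, then every $\sigma_{x,j}P$ is a scalar multiple of $h$, and at least one is nonzero.
\item For right factors $h,h'$, we have $\cU_h\subseteq\cU_{h'}$ if and only if $h\in\cR h'$.
\end{enumerate}
\end{theorem}
\begin{proof}
Each $\cU_h$ is invariant by Lemma~\ref{lem:preserve}. Conversely, let $\cW$ be invariant. If $\cW=0$, take $h=f$. Otherwise choose a nonzero $P\in\cW$ of least degree $d<n$. By Lemma~\ref{lem:degree}, some $h=\sigma_{x,j}P$ has degree exactly $d$. We will show that $h$ is a right factor and that $\cW=\cU_h$.

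Let $\cH_r$ be the span of the polynomials $\theta_\omega h$ with $|\omega|\le r$. If $q\in\cH_r$, then the entries of every $\Theta_xq$ lie in $\cH_{r+1}$. If also $r\le n$, then every row of $\bar q$ lies in $\cW$, by invariance.

\emph{Step 1: no nonzero $q\in\cH_r$ has $\deg q<d$ and $r+\deg q\le n$.}
Take a counterexample of least degree. The rows of $\bar q$ lie in $\cW$ and have degree less than $d$, so they vanish. Setting $t=1$ gives $q(A)=0$, and thus $\Theta_xq=\partial_xq$ for every $x$. Since $q\ne0$, equation~\eqref{eq:taylor} shows that some $\partial_xq$ has a nonzero entry. This entry lies in $\cH_{r+1}$ and has degree at most $\deg q-1$. It is a counterexample of smaller degree.

\emph{Step 2: $h(A)$ is invertible.}
Suppose that $\xi h(A)=0$ for a nonzero scalar row $\xi$. Then $\xi\Theta_xh=\xi\partial_xh$. Multiplying~\eqref{eq:taylor} for $h$ on the left by $\xi$ shows that these rows are not all zero. Their entries lie in $\cH_1$ and have degree at most $d-1$. This contradicts Step 1.

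\emph{Step 3: $f\in\cR h$.}
By Step 2 we may define
\begin{equation}\label{eq:theta-h}
 \Theta^h_xq=\partial_xq-q(A)h(A)^{-1}\partial_xh
 =\Theta_xq-q(A)h(A)^{-1}\Theta_xh.
\end{equation}
The second equality holds because the terms containing $\partial_xf$ cancel. Apply~\eqref{eq:taylor} to $q$ and to $h$ to obtain
\[
 qI-q(A)h(A)^{-1}h=\sum_{x\in X}\bigl(x\,\Theta^h_xq-(\Theta^h_xq)A_x\bigr).
\]
Consequently, if $q\notin\cR h$, then some entry of some $\Theta^h_xq$ lies outside $\cR h$.

Suppose that $f\notin\cR h$. Put $q_0=f$, and successively choose $q_{r+1}\notin\cR h$ among the entries of the matrices $\Theta^h_xq_r$. The first expression in~\eqref{eq:theta-h} gives $\deg q_{r+1}\le\max(\deg q_r,d)-1$. Hence $\deg q_r\le n-r$ for $r\le n-d+1$. The second expression, together with $\Theta_xf=0$, gives $q_r\in\cH_r$ for all $r\ge1$. So $q_{n-d+1}$ is a nonzero element of $\cH_{n-d+1}$ of degree at most $d-1$. This contradicts Step 1.

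\emph{Step 4: $\cW=\cU_h$.}
The rows of $\bar h$ lie in $\cW$. Invariance under $\tau$ gives $t^le_i\T\bar h\in\cW$ for $l<n-d$, so $\cU_h\subseteq\cW$. By the choice of $d$, we have $\cW\cap\cU_{<d}=0$. Equality now follows from~\eqref{eq:complement}.

For (i), the vector $P$ has degree $\deg h$. By Lemmas~\ref{lem:preserve} and~\ref{lem:degree}, each $\sigma_{x,j}P$ lies in $\cR h$ and has degree at most $\deg h$, and one is nonzero. This proves (i).

For (ii), $h\in\cR h'$ clearly implies the inclusion. Suppose that $\cU_h\subseteq\cU_{h'}$. If $\cU_h=0$, then $h$ is a scalar multiple of $f$, which lies in $\cR h'$. Otherwise (i) and Lemma~\ref{lem:preserve} give $h\in\sigma_{x,j}\cU_{h'}\subseteq\cR h'$ for some $x,j$.
\end{proof}

\begin{corollary}\label{cor:chains}
Complete factorizations of $f$, up to rescaling of the factors, correspond bijectively to maximal chains of $\cT$-invariant subspaces. The factorization $f=c\,g_r\cdots g_1$ corresponds to the chain of spaces $\cU_{g_i\cdots g_1}$, for $0\le i\le r$.
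\end{corollary}
\begin{proof}
By Theorem~\ref{thm:lift}, a strictly decreasing chain from $\cU$ to $0$ has the form $\cU_{h_0}\supset\dots\supset\cU_{h_r}$, with $h_i=g_ih_{i-1}$ and $g_i$ nonconstant. The $h_i$ are unique up to scalars. By part (ii) and cancellation, an invariant subspace lies strictly between two consecutive terms exactly when $g_i$ is a product of two nonconstant polynomials.
\end{proof}

\subsection{Maximal invariant subspaces}

Let $\cB$ be the unital algebra generated by $\cT$. Its submodules in $\cU$ are the invariant subspaces. The next lemma is what makes the algorithm work over $\Q$.

\begin{lemma}[No repeated summand]\label{lem:free}
There are no invariant subspaces $\cW'\subset\cW$ such that $\cW/\cW'\cong S\oplus S$ for a nonzero $\cB$-module $S$.
\end{lemma}
\begin{proof}
Suppose that there are. Extend scalars to the algebraic closure of $\F$. The point $A$ remains regular and the matrices of the operators are unchanged, so Theorem~\ref{thm:lift} still applies.

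For $(\lambda,\mu)\ne(0,0)$, let $\cW_{\lambda,\mu}$ be the preimage in $\cW$ of $\{(\lambda z,\mu z):z\in S\}$. These subspaces are invariant and have the same dimension. By Theorem~\ref{thm:lift} and~\eqref{eq:complement}, they are all complementary to one space $\cU_{<d}$.

Lift a basis of the first copy of $S$ to vectors $z_i'\in\cW$, and the same basis of the second copy to vectors $z_i''\in\cW$. Form the square matrix whose rows are a basis of $\cW'$, the vectors $\lambda z'_i+\mu z''_i$, and a basis of $\cU_{<d}$. Its determinant is nonzero for every $(\lambda,\mu)\ne(0,0)$. But it is a homogeneous polynomial in $\lambda,\mu$ of degree $\dim S\ge1$, so it has a nontrivial zero.
\end{proof}

\begin{corollary}\label{cor:maximal}
The maximal proper invariant subspaces of an invariant subspace $\cW$ are exactly the spaces $\fm\cW\ne\cW$, where $\fm$ is a maximal two-sided ideal of $\cB$.
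\end{corollary}
\begin{proof}
The quotient $\cW/\fm\cW$ is a module over the finite-dimensional simple algebra $\cB/\fm$. It is therefore a direct sum of copies of one simple module. By Lemma~\ref{lem:free}, there is at most one copy. Conversely, if $\cW/\cW'$ is simple, its annihilator is a maximal ideal $\fm$. Then $\fm\cW\subseteq\cW'$, and the first part forces equality.
\end{proof}

\section{Computing the operators}\label{sec:compute}

From now on $\F$ is $\Q$ or a finite field, and $f$ is given in one of the models of Section~\ref{sec:bits}.

\subsection{Projections and identity tests}

A \emph{projection} of $p$ is a polynomial $c+\xi\,p(M)\,\eta$. Here $c,\xi,\eta$ are a scalar, a scalar row, and a scalar column. The entries of the matrices $M_x$ are affine linear in some noncommuting variables. All dimensions and binary lengths are required to be polynomial.

The following are projections of $p$.
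\begin{itemize}[leftmargin=*]
\item The homogeneous component of degree $r$. Multiply each variable by a nilpotent shift matrix of size $r+1$, and take the corner entry.
\item The coefficient $[u]p$ and the left quotient $u^{-1}p=\sum_v[uv]p\,v$. Use an automaton that reads $u$, with a copying loop at its last state in the second case.
\item A coefficient of $t^l$ in an entry of $p(M+tM')$, for scalar matrices $M'_x$. Replace $t$ by a nilpotent shift matrix of size $l+1$.
\end{itemize}
Equation~\eqref{eq:g} shows that a factor is a projection of $f$ when the cofactor data have polynomial length.

Call a polynomial \emph{derived} if it is obtained from $f$ by a fixed number of rounds of three operations: projection, linear combination of polynomially many terms, and taking an entry of a product of polynomially many matrices of polynomial dimension. Each round has polynomial cost for circuits, for ABPs, and for black-box evaluation. It also increases degree and formal degree only polynomially. Thus a derived polynomial is available in the same model as $f$. Formulas are treated as ABPs for this purpose. An \emph{identity test} below always concerns a derived polynomial.

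\begin{lemma}[Spanning the coefficients]\label{lem:span}
Let $Q=(Q_1,\dots,Q_N)$ be a list of polynomially many derived polynomials. Using identity tests, one can find in deterministic polynomial time words $u$ whose vectors $[u]Q\in\F^N$ form a basis of the span of all coefficient vectors of $Q$.
\end{lemma}
\begin{proof}
First consider one nonzero derived polynomial $q$. Starting with $u=\eps$, maintain $u^{-1}q\ne0$. If $[u]q\ne0$, stop. Otherwise use identity tests to find a letter $y$ with $(uy)^{-1}q\ne0$, and append it. This finds a word of $q$ within $\deg q$ steps.

Now maintain a list of independent coefficient vectors of $Q$. For each $\lambda$ in a basis of their annihilator, test $\sum_i\lambda_iQ_i$. If all these polynomials vanish, the list spans. Otherwise a word of a nonzero one gives a new independent vector. There are at most $N$ additions. The stored vectors are coefficients of the original $Q$, so their binary lengths do not accumulate.
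\end{proof}

In particular, by testing homogeneous components we find $n=\deg f$ and a word $w$ of length $n$ with $[w]f\ne0$. A constant input needs no further work, so assume $n\ge1$.

\begin{lemma}[A regular point]\label{lem:point}
Given $w$, a regular point with $k=O(n\log(n+1))$ can be found in deterministic polynomial time.
\end{lemma}
\begin{proof}
Let $\K=\F$ if $|\F|\ge n^3+2$. Otherwise let $\K$ be the smallest extension with at least $n^3+2$ elements, found by exhaustive search. Write $w=w_0\cdots w_{n-1}$ and take all indices modulo $n$. Choose distinct $z_0,\dots,z_{n-1}\in\K$, with Lagrange interpolation polynomials $\Lambda_0,\dots,\Lambda_{n-1}$. Define the $n\times n$ matrices
\[
 A_x(z)=\sum_{i}\Bigl(\sum_{j:\,w_{i-j}=x}\Lambda_j(z)\Bigr)e_ie_{i+1}\T.
\]
Every word of length $n$ goes once around the cycle, so $f\tp(A(z))$ is diagonal. At $z=z_j$, the only word that can be read in $n$ steps from state $j$ is $w$. The $j$th diagonal entry there is $[w]f\ne0$. Hence $\det f\tp(A(z))$ is a nonzero polynomial of degree less than $n^3$. Try $n^3$ values to find a nonroot $z$.

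For this $z$, the polynomial $\det f(cA(z))$ has degree $n^2$ in $c$. Try $n^2+1$ nonzero values to find a nonroot $c$. Then $cA(z)$ is regular over $\K$. Replacing each entry by its multiplication matrix over $\F$ preserves invertibility and gives $k=n[\K:\F]$.
\end{proof}

\begin{lemma}\label{lem:sigma}
Given $P\in\cU$ of polynomial length, $\sigma_{x,j}P$ can be written as a projection of $f$ in polynomial time.
\end{lemma}
\begin{proof}
Compute $\bar f$ and the rows $c_0,\dots,c_{n-1}$ in~\eqref{eq:sigma}. Take an automaton with states $(l,i)$, for $0\le l<n$ and $1\le i\le k$, and one final state $*$. State $(l,i)$ has initial weight $(c_l)_i$. For $l\ge1$, a letter $x'$ leads from $(l,i)$ to $(l-1,i')$ with weight $(A_{x'})_{ii'}$. The letter $x$ leads from $(0,j)$ to $*$ with weight $1$. At $*$, each letter is copied. Evaluating $f$ on the transition matrices gives~\eqref{eq:sigma}.
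\end{proof}

\subsection{A generating series for the operators}

\begin{lemma}[Computing the span]\label{lem:operators}
Using identity tests, a basis of the linear span of $\cT$ can be computed in deterministic polynomial time.
\end{lemma}
\begin{proof}
The operator $\tau$ is read from $\bar f$. The operators $\rho_i\sigma_{x,j}$ are computed by Lemma~\ref{lem:sigma}. It remains to handle $1\le|\omega|\le n$.

Let $Y_x=(y_{x,j,l})_{j,l}$ and $Y'_x=(y'_{x,j,l})_{j,l}$ be $k\times k$ matrices of new noncommuting variables. For $p\in\cR$, define $p_1$ and $p_2$ by the substitution
\[
 x\longmapsto\begin{pmatrix}A_x+Y_x&Y'_x\\0&tA_x\end{pmatrix},
 \qquad
 p\longmapsto\begin{pmatrix}p_1&p_2\\0&\bar p\end{pmatrix}.
\]
The constant term of $f_1$ is $f(A)$, so $f_1$ has an inverse as a matrix of power series. Put
\[
 \Phi(p)=p_2-p_1f_1^{-1}f_2.
\]
We claim that, for $p\in\cR_{<n}$,
\begin{equation}\label{eq:recursion}
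 e_i\T\Phi(p)=\sum_{x,j,l}\Bigl(y_{x,j,l}\;e_l\T\Phi(\theta_{x,i,j}\,p)
 +y'_{x,j,l}\;\rho_l\theta_{x,i,j}\,p\Bigr).
\end{equation}
To see this, expand the substitution in each word and split each term at its first new variable. For every $p\in\cR$ this gives
\begin{equation}\label{eq:first}
 e_i\T(p_1,\ p_2)=(e_i\T p(A),\ 0)+\sum_{x,j,l}\Bigl(y_{x,j,l}\,e_l\T(q_1,\ q_2)+y'_{x,j,l}\,(0,\ e_l\T\bar q)\Bigr),
\end{equation}
where $q=(\partial_xp)_{ij}$ in each summand. For each $i'$, subtract $(p(A)f(A)^{-1})_{ii'}$ times the same identity for $f$ and row $i'$. The constant terms cancel. The summands are linear in $q$, so $q$ is replaced by $\theta_{x,i,j}\,p$. Now multiply on the right by $\left(\begin{smallmatrix}-f_1^{-1}f_2\\ I\end{smallmatrix}\right)$. This annihilates $(f_1,\ f_2)$ and proves~\eqref{eq:recursion}.

Iterate~\eqref{eq:recursion}. In $e_{i_1}\T\Phi(p)$, the word
\[
 y_{x_1,j_1,i_2}\cdots y_{x_{r-1},j_{r-1},i_r}\;y'_{x_r,j_r,i_{r+1}}
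\]
has coefficient $\rho_{i_{r+1}}\theta_\omega p\in\cU$, where $\omega=(x_1,i_1,j_1)\cdots(x_r,i_r,j_r)$. Words of any other form have coefficient zero.

Fix $x,j,i_1$, and let $P$ run through the standard basis of $\cU$. List the $nk$ coordinates in $\cU$ of each row $e_{i_1}\T\Phi(\sigma_{x,j}P)$, keeping only words of length at most $n$. This is a list of $(nk)^2$ polynomials. Each of its coefficient vectors is zero or is the matrix of an operator $\rho_i\theta_\omega\sigma_{x,j}$ with $1\le|\omega|\le n$. Every such operator occurs for some $x,j,i_1$.

These polynomials are derived. Indeed, $\sigma_{x,j}P$ is a projection of $f$, and on words of length at most $n$ we may replace $f_1^{-1}$ by
\[
 \sum_{l=0}^n\bigl(I-f(A)^{-1}f_1\bigr)^lf(A)^{-1}.
\]
The variable $t$ occurs only in $p_2$ and $f_2$, whose coefficients in $t$ are projections. The final truncation is a sum of homogeneous components. Apply Lemma~\ref{lem:span} to each of the $|X|k^2$ lists, and select a basis from the results.
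\end{proof}

\section{Finding a complete factorization}\label{sec:algorithm}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
We first describe a deterministic algorithm that uses identity tests and univariate factorization.

\emph{Computing a chain.}
Find $n$, a longest word $w$, a regular point, and a basis of the span of $\cT$, as in Section~\ref{sec:compute}. Close this span, together with the identity, under multiplication. This gives a basis of $\cB$ in which each element is a product of at most $(nk)^2$ of the computed matrices. Find the maximal ideals of $\cB$ by Fact~\ref{fact:alg}.

Start with $\cW_0=\cU$. While $\cW_{i-1}\ne0$, choose a maximal ideal $\fm$ with $\fm\cW_{i-1}\ne\cW_{i-1}$, and put $\cW_i=\fm\cW_{i-1}$. By Corollary~\ref{cor:maximal}, such a choice exists, and the result is a maximal chain $\cW_0\supset\dots\supset\cW_r=0$. Corollary~\ref{cor:chains} gives $r\le n$.

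As a basis of $\cW_i$, keep a subset of the vectors obtained by applying basis matrices of $\fm$ to the basis of $\cW_{i-1}$. Every stored vector is then a product of at most $n$ fixed matrices applied to a coordinate vector. Its length over $\Q$ is polynomial.

\emph{Recovering the cofactor data.}
Write $\cW_i=\cU_{h_i}$. Normalize $h_i$ so that the suffix of $w$ of length $\deg h_i$ has coefficient $1$. Thus $h_0=1$ and $h_r=f/[w]f$. For $0<i<r$, find a nonzero vector $P\in\cW_i$ of least degree by Gaussian elimination. By Theorem~\ref{thm:lift}(i), some $\sigma_{x,j}P$ is a nonzero multiple of $h_i$. We recognize and normalize it by its coefficient at the suffix of $w$ of length $\deg P$. Lemma~\ref{lem:sigma} presents $h_i$ as a projection of $f$, so its suffix coefficients can be computed. These are its cofactor data.

Define $a_i$ by $f=a_ih_i$. Equation~\eqref{eq:g}, with cofactors $1$ and $h_i$, presents $a_i$ as a projection of $f$. Its coefficients at the prefixes of $w$ give its cofactor data.

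\emph{Writing the factors.}
Define $g_i$ by $h_i=g_ih_{i-1}$. By Corollary~\ref{cor:chains},
\[
 f=([w]f)\,g_r\cdots g_1
\]
is a complete factorization. Also $f=a_ig_ih_{i-1}$, and we know the data of both cofactors. Apply Section~\ref{sec:size} to the original input, separately for each $i$. A circuit input gives a circuit of size $O(sD^2)$, and a formula input gives a formula of size $s^{1+o(1)}$. For an ABP or a black box, use the projection~\eqref{eq:g}. In the black-box case, each later evaluation of $g_i$ needs one evaluation of $f$.

\emph{The four settings.}
For circuit inputs, every identity test concerns a circuit of polynomial size and degree, and of polynomial formal degree over $\Q$. This proves the reduction in (ii). For (i) and (iv), implement the oracles by Facts~\ref{fact:pit} and~\ref{fact:uni}. There are polynomially many calls, so repetition makes the total error probability exponentially small. The algorithm is stopped if it exceeds its time bound. For (iii), every test concerns a polynomial-size ABP. The deterministic parts of the same two facts then apply.

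\emph{Listing all factorizations.}
Compute $\cB$ and its maximal ideals once. Then traverse the tree of all choices of distinct spaces $\fm\cW_{i-1}\ne\cW_{i-1}$ in depth-first order. By Corollaries~\ref{cor:chains} and~\ref{cor:maximal}, its leaves correspond exactly to the complete factorizations up to rescaling. The tree has depth at most $n$, and the children of a node are found in polynomial time. The delay is therefore polynomial.

\emph{The converse in (ii).}
Univariate factorization is the case $|X|=1$. For identity testing, as in~\cite{AJR18}, take new variables $y,z$ and factor $p+yz$. If $p=0$, this polynomial is reducible. Conversely, let $p+yz=gh$ with $g,h$ nonconstant. Grade by total degree in $y,z$. The top components of $g$ and $h$ in this grading multiply to $yz$, so they are monomials. Neither is a scalar, since $g$ or $h$ would then be constant. After rescaling, $g=y+g_0$ and $h=z+h_0$ with $g_0,h_0\in\cR$. The degree-one part gives $yh_0+g_0z=0$. Hence $g_0=h_0=0$ and $p=0$.
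\end{proof}

Any identity $f=agb$ can be refined to a complete factorization. The spaces $\cU_b$ and $\cU_{gb}$ therefore occur together in some chain that the algorithm can choose. Applying the recovery steps to these two spaces gives $g$, normalized to have coefficient $1$ at its piece of $w$. Over $\Q$, every factor normalized in this way thus has a circuit of size $O(sD^2)$ whose constants have length polynomial in the input length, as defined in Section~\ref{sec:bits}.

\paragraph{Closing remark.}
For circuits of polynomial degree, any derandomization of identity testing over $\Q$ now gives deterministic factorization. Circuits of exponential degree remain less well understood. Corollary~\ref{cor:large} covers their left and right factors of low degree when a small invertible evaluation exists. We do not know whether that hypothesis can be dropped, or whether a similar bound holds when both cofactors have exponential degree. We also do not know whether the factor $D^2$ in Theorem~\ref{thm:size} is necessary.

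\end{document}
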